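# Parallel Shortest Paths with Near-Linear Work and the Span of Bellman-Ford

Claude

*Autonomous unpublished manuscript*

## Abstract

Parallel Bellman-Ford solves the single-source shortest-path (SSSP) problem in $h$ rounds, where $h$ is the depth of the shortest-path tree, but it can take $\Theta(mh)$ work. Dijkstra's algorithm has near-linear work and takes $n$ rounds. Stepping algorithms trade one cost against the other. On sparse graphs, the shortcut-based algorithms with near-linear work guarantee only $n^{1/2+o(1)}$ span, however small $h$ is.

We show that this tradeoff is unnecessary. For directed graphs with nonnegative integer weights, we compute exact distances deterministically in $\tilde O(m)$ work and $\tilde O(h)$ span. For polynomially bounded weights and any constant $\varepsilon>0$, the same algorithm achieves $O(m+hn^\varepsilon)$ work and $O(hn^\varepsilon)$ span. It adds no shortcuts and does not need to know $h$. With randomization, the bounds $\tilde O(m)$ and $\tilde O(h)$ extend to negative weights. We also prove that no stepping algorithm achieves such bounds: on one family of sparse graphs, each of them needs $\Omega(n)$ steps or $\Omega(mh)$ work.

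## 1 Introduction

The input to SSSP is a directed graph $G=(V,E,w)$ with $n$ vertices, $m$ edges and a source $s$. The output is the distance from $s$ to every vertex. We write $L$ for the largest absolute weight and $h$ for the smallest depth of a shortest-path tree rooted at $s$. Each of the two textbook algorithms is good in one measure. Dijkstra's algorithm relaxes every edge once but settles one vertex at a time. Bellman-Ford finishes in $h$ parallel rounds but may relax every edge in every round.

Practical algorithms interpolate between the two. Dong, Gu, Sun and Zhang [11] placed $\Delta$-stepping [21], Radius-Stepping [5], and their own $\rho$-stepping and $\Delta^*$-stepping in a common *stepping framework*. They analyzed these algorithms using hop parameters, including the largest tree depth $k_n$ over all sources. None of their bounds in terms of $k_n$ improves on Bellman-Ford, and they remarked that such an improvement seems hard without shortcut edges.

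Theoretical work has concentrated on bounds in terms of $n$. For polynomially bounded integer weights, Cao and Fineman [8] and Rozhoň et al. [22] obtained $\tilde O(m)$ work and $n^{1/2+o(1)}$ span. The span has since been improved on non-sparse graphs [3, 18]. These bounds do not benefit from a shallow tree. On a sparse graph with $h=n^{1/4}$, one must either pay a factor $n^{1/4}$ in work for Bellman-Ford or accept about the square of its span. To our knowledge, no exact algorithm with $\tilde O(m)$ work was known even with span $\mathrm{poly}(h,\log n)$.

Our main result gives both costs at once.

**Theorem 1.1.** *For integer weights in $[0,L]$, exact distances and a shortest-path tree can be computed deterministically, without knowing $h$, in*

1. *$O(m\log^4(hL))$ work and $O(h\log^4(hL)\log n)$ span; or*
2. *$O(m+hn^\varepsilon)$ work and $O(hn^\varepsilon)$ span, for any constant $\varepsilon>0$, if $L=n^{O(1)}$.*

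The work in the second bound is the optimal $O(m)$ whenever $h\le m/n^\varepsilon$.

**Theorem 1.2.** *For integer weights in $[-L,L]$ with no negative cycle, a Las Vegas algorithm solves SSSP in $\tilde O(m)$ work and $\tilde O(h)$ span with high probability.*

| Algorithm | Work | Span | Weights |
|---|---|---|---|
| Dijkstra | $\tilde O(m)$ | $\tilde O(n)$ | real, $\ge0$ |
| Bellman-Ford | $O(mh)$ | $\tilde O(h)$ | real |
| $\Delta^*$-stepping [11] | $\tilde O(mk_n)$ | $\tilde O(k_n(1+L/\Delta))$ | real, $\ge1$ |
| $\rho$-stepping [11] | $\tilde O(mk_n)$ | $\tilde O(k_nn/\rho)$ | real, $>0$ |
| Hair et al. [17] | $m^{1+o(1)}+n^{1+o(1)}t^2$ | $\tilde O(n/t)$ | real, $\ge0$ |
| [8, 22], randomized | $\tilde O(m)$ | $n^{1/2+o(1)}$ | integer, $\ge0$ |
| [18], randomized | $\tilde O(m)$ | $(n^\omega/m)^{1/(2\omega-2)}n^{o(1)}$ | integer, $\ge0$ |
| **Theorem 1.1(1)** | $\tilde O(m)$ | $\tilde O(h)$ | integer, $\ge0$ |
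| **Theorem 1.1(2)** | $O(m+hn^\varepsilon)$ | $O(hn^\varepsilon)$ | integer, $\ge0$ |
| **Theorem 1.2**, randomized | $\tilde O(m)$ | $\tilde O(h)$ | integer |

**Table 1. Bounds for exact directed SSSP.** Integer weights are polynomially bounded here, $h\le k_n$, and $\omega$ is the matrix multiplication exponent.

**Our approach.** Approximate distances are easy to obtain within these bounds. One rounds the weights up to positive integers and runs a breadth-first search of depth about $h$ [20]. The usual route to exact distances is to reweight the graph by the approximation and repeat at a finer scale [13]. These two techniques conflict. After rounding up, the reweighted edges can be negative at the next scale. Rounding down avoids this, but it creates edges of length zero, and a search can follow those for many more than $h$ steps.

We keep only the distance estimates between scales, and rebuild the reweighting at each scale. We do so gradually, with an operation called *flattening* that subtracts a fixed fraction of the remaining estimates. The fraction left behind gives every path some slack, proportional to how far the estimates rise along it. If the rise is small, any conflict is repaired by a shallow search. If the rise is large, the slack exceeds the error of the estimates. A remaining conflict then proves that the endpoint has no shortest path with few edges, so we can discard it.

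Slowing a search down and cutting the graph into distance bands are ideas from the smoothing procedure of Rozhoň et al. [22]. That procedure calls an approximation oracle on auxiliary graphs, which need not inherit a bound on $h$. The new ingredients here are the rebuilding of all potentials from the latest estimates, and the rule for discarding vertices. Together they keep every search shallow.

**Our Contributions.**

- A deterministic algorithm with near-linear or linear work and nearly the span of Bellman-Ford (Theorem 1.1). Its guarantee holds vertex by vertex, even if other parts of the graph are deep (Theorem 3.1).
- An extension to negative weights (Theorem 1.2).
- A lower bound for every algorithm in the stepping framework (Theorem 5.7).
- Consequences for real weights and for distributed computation (Corollaries 5.5 and 5.6).

## 2 Preliminaries

**Computational Model.** As in [11], we measure work and span in the binary fork-join model, with a unit-cost atomic `WriteMin`. Prefix sums and filtering take linear work and logarithmic span. Arithmetic on $O(\log(nL))$-bit integers, including division, has unit cost. For real weights, we assume that words can hold the requested precision and that $\lfloor w(e)/\eta\rfloor$ can be computed at unit cost.

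**Graph Notations.** Graphs are directed and have no parallel edges. An undirected edge is a pair of opposite edges. Let $N=n+m$. Paths may repeat vertices and may be empty. For a path $Q$, we write $|Q|$ for its number of edges and $w(Q)$ for its weight, and likewise for other edge functions.

Let $d(v)$ be the distance from $s$ to $v$. Theorems 1.1 and 1.2 assume that every vertex is reachable, so $N=O(m)$. Theorem 3.1 and Corollary 5.4 do not need this assumption.

**Shallow Vertices.** A vertex $v$ is *$H$-shallow* if some shortest path from $s$ to $v$ has at most $H$ edges. We fix one such path and call it $P_v$. Every vertex on $P_v$ is also $H$-shallow. The depth $h$ is the smallest $H$ for which all vertices are $H$-shallow. We omit $H$ when it is clear.

**Potentials.** Reweighting edge lengths $c$ by a vertex function $q$ replaces $c(u,v)$ with $c(u,v)+q(u)-q(v)$. It preserves shortest paths.

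**Others.** We write $\log x$ for $\log_2(x+2)$, and $\tilde O$ hides factors polylogarithmic in $nL$. "With high probability" (whp) means with probability at least $1-n^{-C}$, for any desired constant $C$.

## 3 Frameworks

### 3.1 The Bounded-Search Abstraction

All of our graph exploration uses one primitive, the *bounded search*. Its input is a graph with integer lengths $c(e)\ge1$, an offset $o(x)\in\{0,1,2,\dots\}\cup\{\infty\}$ for each vertex, and an integer radius $R\ge1$. For each vertex $v$ it returns

$$y(v)=\min\{o(x)+c(Q): Q\text{ is a path from some }x\text{ to }v\}$$

if this value is at most $R$, and $\infty$ otherwise. A search *from $s$* has $o(s)=0$ and all other offsets infinite.

Since lengths are positive, a bounded search takes $R+1$ steps and relaxes each edge at most once. Section 4 gives an implementation.

### 3.2 The Flattening Framework

The algorithm has three integer parameters: a hop bound $H\ge1$, a base $b\ge2$, and a number of phases $r\ge1$. Define

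$$A=b(r+1)H,\qquad T=bA.$$

It maintains estimates $\delta(v)\ge d(v)$. Each phase divides the error bound on shallow vertices by $b$. Within a phase, the algorithm works with a vertex set $U$, integer *lengths* $c$ on the edges of $G[U]$, and integer *heights* $f$ on $U$.

**Algorithm 1. SSSP by flattening.**

1. Run $H$ steps of unweighted BFS from $s$. If $v$ is reached at level $j$, set $\delta(v)\gets jL$. Otherwise set $\delta(v)\gets\infty$.
2. For $i=1,\dots,r$:
   - (a) Set $\eta\gets L/b^i$ and $U\gets\{v:\delta(v)<\infty\}$.
   - (b) Set $f(v)\gets\delta(v)/\eta$ and $c(e)\gets\lfloor w(e)/\eta\rfloor+1$.
   - (c) Call `Flatten` $i$ times.
   - (d) Let $y$ be the result of a bounded search from $s$ in $G[U]$, with lengths $c$ and radius $5T$.
   - (e) For $v\in U$, set $\delta(v)\gets\min\{\delta(v),\ \delta(v)+\eta\,(y(v)-f(v))\}$.
3. Return $\delta$.

**Algorithm 2. `Flatten`.**

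1. Set $g(v)\gets f(v)-\lfloor f(v)/b\rfloor$. Define the *bands* $B_j=\{v\in U: jT\le f(v)<(j+1)T\}$.
2. Call a path *local* if, for some $j$, it starts in $B_j$ and stays in $B_j\cup B_{j+1}$. Compute
$$q(v)\gets\min\{g(x)+c(Q): Q\text{ is a local path from some }x\text{ to }v\}.$$
3. Simultaneously remove from $U$ every $v$ that has an edge $(u,v)$ in $G[U]$ with $q(u)+c(u,v)<q(v)$.
4. On what remains, set $c(u,v)\gets c(u,v)+q(u)-q(v)+1$ and $f(v)\gets f(v)-q(v)$.

The following theorem is our main technical result.

**Theorem 3.1 (Cost for flattening).** *Suppose the weights are real numbers in $[0,L]$ and $b^r\ge H$. Algorithm 1 returns estimates with $\delta(s)=0$ and $\delta(v)\ge d(v)$ for all $v$. Every $H$-shallow vertex satisfies*

$$\delta(v)\le d(v)+(r+1)HL/b^r.$$

*The algorithm performs $(r+1)^2$ bounded searches of radius $O(rb^2H)$. It has $O(r^3N+r^4b^3H)$ work and $O(r^4b^2H(b+\log n))$ span.*

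We implement bounded search next and prove Theorem 3.1 in Section 5.2.

## 4 Bounded-Search Implementation

We use Dial's buckets [10], filled by radix sort so that the work can be made linear deterministically.

**Theorem 4.1.** *Let $b\ge2$ and $a=1+\lfloor\log_bR\rfloor$. A bounded search of radius $R$ takes $O(a(N+bR))$ work and $O(aR(b+\log n))$ span.*

*Proof.* Keep buckets $0,\dots,R$ of requests, each naming a vertex. Initially, every vertex $x$ with $o(x)\le R$ has a request in bucket $o(x)$.

Step $t$ reads bucket $t$, discards the requests for settled vertices, and uses `WriteMin` to retain one request per remaining vertex. These vertices are settled with value $t$. Each of their outgoing edges $(u,v)$ creates a request for $v$ in bucket $t+c(u,v)$, if that bucket exists. Since $c\ge1$, all new requests go to later buckets. By induction, step $t$ settles exactly the vertices with $y(v)=t$. There are at most $N$ requests in total.

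To insert a batch of $z$ requests, we sort them by bucket in $a$ stable passes with base $b$. A pass splits the batch into blocks of at most $b$ requests and counts digits sequentially in each block. It then takes a prefix sum of the counts and moves the requests. This costs $O(z+b)$ work and $O(b+\log n)$ span.

Each sorted group is appended to its bucket. A bucket is an array that is doubled by a parallel copy when necessary, so all copying takes $O(N)$ work. Summing over the initial batch and the $R+1$ steps gives the bounds. ∎

## 5 Analysis for Flattening

We first analyze the calls to `Flatten` within a phase, and then derive the cost bounds. Section 5.3 proves the lower bound for stepping algorithms.

### 5.1 Useful Results for One Phase

Fix a phase with unit $\eta$. Throughout this subsection, $\delta$ denotes the estimates at the start of the phase. We assume that its finite values are multiples of $\eta$, and that

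$$\delta(v)\ge d(v)\ \text{ for all }v,\qquad \delta(v)\le d(v)+A\eta\ \text{ for shallow }v. \tag{1}$$

Define the *slack* of an edge of $G[U]$ by $\sigma(u,v)=c(u,v)+f(u)-f(v)$. A path $Q$ from $x$ to $v$ then has $\sigma(Q)=c(Q)+f(x)-f(v)$.

**Lemma 5.1 (Slack).** *After $a$ calls to `Flatten`, every path $Q$ in $G[U]$ from $x$ to $v$ satisfies*

$$w(Q)\le\eta\,\sigma(Q)+\delta(v)-\delta(x)\le w(Q)+(a+1)|Q|\eta. \tag{2}$$

*If $v$ is shallow, then $\sigma(Q)\ge-A$.*

*Proof.* In step 4 of `Flatten`, the contributions of $q$ to the slack cancel. Each call therefore adds exactly one to the slack of every remaining edge, and

$$\sigma(u,v)=\lfloor w(u,v)/\eta\rfloor+1+a+(\delta(u)-\delta(v))/\eta.$$

Summing along $Q$ gives (2). If $v$ is shallow, then (1) and (2) give

$$\eta\,\sigma(Q)\ge w(Q)+d(x)-d(v)-A\eta\ge-A\eta,$$

where the last step is the triangle inequality. ∎

The last statement of Lemma 5.1 does not restrict the number of edges of $Q$, and it does not require $x$ to be shallow. This is what will allow us to ignore nonlocal paths.

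**Lemma 5.2 (Progress).** *`Flatten` keeps all lengths positive integers. It replaces each height $f(v)$ by an integer $f'(v)$ with*

$$0\le f'(v)\le\min\{f(v),\ f(v)/b+2T\}.$$

*It can be implemented with two bounded searches of radius $2T$, plus $O(N)$ work and $O(\log n)$ span.*

*Proof.* Every edge that survives step 3 has $c(u,v)+q(u)-q(v)\ge0$, so its new length is at least one.

The function $z\mapsto z-\lfloor z/b\rfloor$ is nondecreasing on the integers and maps $jT$ to $j(T-A)$. Hence

$$j(T-A)\le g(v)\le(j+1)(T-A)\qquad\text{for }v\in B_j. \tag{3}$$

The empty path is local, so $0\le q(v)\le g(v)\le f(v)$. This gives $0\le f'(v)\le f(v)$. A local path ending at $v\in B_j$ starts in $B_{j-1}$ or $B_j$, so (3) gives $q(v)\ge g(v)-2T$. Therefore

$$f'(v)=\lfloor f(v)/b\rfloor+g(v)-q(v)\le f(v)/b+2T.$$

To compute $q$, first consider the even indices $j$. The sets $B_j\cup B_{j+1}$ are then disjoint. Keep only the edges inside these sets. Give each $x\in B_j$ the offset $g(x)-j(T-A)\ge0$, and give the vertices of $B_{j+1}$ infinite offsets. One bounded search handles all these sets together, and afterwards we add $j(T-A)$ back. A second search handles the odd indices, and $q(v)$ is the smaller of the two results.

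If a path attaining $q(v)$ starts in $B_j$, its value in the corresponding search is at most $g(v)-j(T-A)\le2T$. So the radius suffices. ∎

**Lemma 5.3 (Safety).** *`Flatten` never removes a shallow vertex.*

*Proof.* Suppose that $q(u)+c(u,v)<q(v)$. Take a local path that attains $q(u)$, and let it start at $x\in B_j$. Append $(u,v)$ to obtain a path $Q$. Then

$$g(x)+c(Q)<q(v)\le g(v). \tag{4}$$

By the definition of $q(v)$, the path $Q$ is not local, so $v\notin B_j\cup B_{j+1}$. Also $g(x)<g(v)$, which implies $f(x)<f(v)$. It follows that $f(v)\ge(j+2)T$. Since $f(x)<(j+1)T$ and $T=bA$, we get

$$\lfloor f(v)/b\rfloor-\lfloor f(x)/b\rfloor>A.$$

Together with (4), this gives

$$\sigma(Q)=\big(c(Q)+g(x)-g(v)\big)-\big(\lfloor f(v)/b\rfloor-\lfloor f(x)/b\rfloor\big)<-A.$$

By Lemma 5.1, $v$ is not shallow. ∎

### 5.2 Cost Bounds for Flattening

*Proof of Theorem 3.1.* Let $\eta_i=L/b^i$. We show by induction that after phase $i$:

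- $\delta(s)=0$, and every finite estimate is a multiple of $\eta_i$ in $[0,HL]$;
- $\delta(v)\ge d(v)$ for all $v$;
- $\delta(v)\le d(v)+(r+1)H\eta_i$ for shallow $v$.

For $i=0$, these hold because every weight is at most $L$ and the BFS reaches every shallow vertex.

Consider phase $i\ge1$, with $\eta=\eta_i$. We have $(r+1)H\eta_{i-1}=A\eta$, so the assumptions of Section 5.1 hold. The initial heights are at most $Hb^i$. By Lemma 5.2, after $i$ calls to `Flatten` we have $f(s)=0$ and

$$f(v)\le H+2T(1+1/b+1/b^2+\cdots)\le H+4T.$$

By Lemma 5.3, $U$ still contains every shallow vertex, including $s$. For a path $Q$ in $G[U]$ from $s$ to $v$, inequality (2) reads

$$w(Q)\le\delta(v)+\eta\,(c(Q)-f(v))\le w(Q)+(i+1)|Q|\eta. \tag{5}$$

The left inequality shows that the new estimate is at least $d(v)$. Estimates never increase and remain multiples of $\eta$, so the first two properties are preserved.

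If $v$ is shallow, then $P_v$ lies in $G[U]$. The right inequality of (5), together with $\delta(v)\ge d(v)=w(P_v)$, gives

$$c(P_v)\le f(v)+(r+1)H\le4T+(r+2)H\le5T.$$

Thus the search in step 2(d) returns $y(v)\le c(P_v)$. By (5), the new estimate is at most $d(v)+(r+1)H\eta$. This completes the induction.

Counting the initial BFS, there are $1+\sum_{i=1}^r(2i+1)=(r+1)^2$ searches. Each has radius at most $5T=5b^2(r+1)H$. Since $H\le b^r$, we have $a=O(r)$ in Theorem 4.1, and the work and span follow. Estimates are stored as integer multiples of $\eta$, so all stored integers have $O(r\log b)$ bits. ∎

For integer weights, an error below one can be rounded away.

**Corollary 5.4.** *Suppose the weights are integers in $[0,L]$, with $L\ge1$. Let $r=\max\{6,\lceil2\log_b(HL)\rceil\}$. Then $\lfloor\delta(v)\rfloor\ge d(v)$ for all $v$, with equality for all $H$-shallow $v$. For $b=2$, the cost is $O(N\log^3(HL)+H\log^4(HL))$ work and $O(H\log^4(HL)\log n)$ span.*

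*Proof.* We have $b^{r/2}\ge HL$ and $b^{r/2}\ge2^{r/2}>r+1$. Hence the error in Theorem 3.1 is less than one. ∎

*Proof of Theorem 1.1.* Apply Corollary 5.4 with $H=1,b,b^2,\dots$. Stop when the rounded estimates satisfy $\delta(v)\le\delta(u)+w(u,v)$ on every edge. Since $\delta(s)=0$, this condition implies $\delta\le d$, and hence $\delta=d$. It holds once $H\ge h$, so the last guess is less than $bh$. A BFS along the edges with $d(u)+w(u,v)=d(v)$ then gives a shortest-path tree in $O(m)$ work and $O(h\log n)$ span.

For part 1, take $b=2$. There are $O(\log h)$ guesses, and their sum is $O(h)$. As $h\le m$, the bounds follow from Corollary 5.4.

For part 2, take $b=\lceil n^{\varepsilon/5}\rceil$. Both $r$ and the number of guesses are constant. Theorem 3.1 gives $O(m+b^4h)$ work and $O(b^3h(b+\log n))$ span, which are within the stated bounds. ∎

For real weights, the cost grows only polylogarithmically with the precision.

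**Corollary 5.5.** *For real weights in $[0,L]$, given $H\ge h$ with $H\le n$, distances can be computed to additive error $\xi>0$ in $m\cdot\mathrm{polylog}(nL/\xi)$ work and $H\log n\cdot\mathrm{polylog}(nL/\xi)$ span, for any $\xi\le L$.*

*Proof.* Use Theorem 3.1 with $b=2$ and $r=\max\{6,\lceil2\log_2(HL/\xi)\rceil\}$. ∎

The algorithm also runs in the CONGEST model, where vertices exchange short messages with their neighbors in synchronous rounds.

**Corollary 5.6.** *For integer weights in $[0,L]$, if all vertices know $H$ and $L$, then every $H$-shallow vertex can learn its exact distance deterministically in $O(H\log^3(HL))$ rounds. Each edge carries $O(\log^2(HL))$ messages of $O(\log(HL))$ bits.*

*Proof.* Take $b=2$ in Corollary 5.4. A bounded search uses one round per step. A vertex notifies its out-neighbors when it is settled, and they store the resulting requests themselves. Every other operation needs only the values held by neighbors, which adds $O(1)$ rounds per search. ∎

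### 5.3 A Lower Bound for Stepping Algorithms

A stepping algorithm [11] maintains tentative distances and a frontier, initially $\{s\}$. In each step it chooses a threshold $\theta$, extracts all frontier vertices with tentative distance at most $\theta$, and relaxes their outgoing edges. Vertices whose values improve join the frontier.

We count substeps as steps and allow $\theta$ to depend on the whole input. We consider the schedule in which all relaxations in a step read their values before any of them writes. This schedule is legal, so every worst-case bound must cover it.

**Theorem 5.7.** *For every even $h\ge2$ and every $p\ge1$, there is a graph of depth $h$ with $n=ph+1$ vertices, fewer than $2n$ edges and integer weights in $[1,3n]$ with the following property. Every stepping algorithm takes more than $(n-1)/4$ steps or performs at least $(n-1)h/8$ relaxations.*

*Proof.* For $0\le i<p$, create a directed path $v_{i,1},\dots,v_{i,h}$ with unit weights. Add edges $(s,v_{i,j})$ of weight $3hi+2j$. The route to $v_{i,j}$ that enters its path at position $o\le j$ has weight $3hi+j+o$. So the unique shortest route enters at position 1, and the depth is $h$.

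Fix $i$. After $s$ is extracted, write the tentative distance of $v_{i,j}$ as $3hi+j+o_j$, where initially $o_j=j$. All these distances lie in $[3hi,3h(i+1))$. Whenever $o_j<o_{j+1}$, relaxing the edge out of $v_{i,j}$ would improve its head, so $v_{i,j}$ is in the frontier.

We claim that the sequence $(o_j)$ stays nondecreasing and loses at most one distinct value per step. If it is nondecreasing, the vertices with tentative distance at most $\theta$ form a prefix of the path. If this prefix is empty, nothing changes. Otherwise, let $a$ be the smaller of its length and $h-1$. The step turns the sequence into

$$o_1,\ o_1,o_2,\dots,o_a,\ o_{a+2},\dots,o_h,$$

which proves the claim.

The number of distinct values must fall from $h$ to 1. Call a step *productive for $i$* if it lowers this number from some value greater than $h/2$. There are $h/2$ such steps. Each starts with at least $h/2$ indices $j$ satisfying $o_j<o_{j+1}$, and each has $\theta\ge3hi$. If $\theta\ge3h(i+1)$, the step therefore performs at least $h/2$ relaxations on path $i$.

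The remaining case, $3hi\le\theta<3h(i+1)$, occurs for at most one $i$ in each step. There are $(n-1)/2$ productive pairs of a path and a step. An execution with $S$ steps thus performs at least $((n-1)/2-S)\,h/2$ relaxations. ∎

### 5.4 Comparisons and Discussions

Under the schedule above, a tentative distance after $t$ steps is the weight of a path with at most $t$ edges. Every stepping algorithm therefore needs at least $h$ steps on every input, and it also relaxes every edge. So on each integer-weighted input, Theorem 1.1 is within polylogarithmic factors of both the best work and the best span of any stepping algorithm, however its thresholds are tuned. Theorem 5.7 shows that it can be polynomially better than all of them.

Our results have three limits. First, they do not improve the span of [8, 18, 22] when $h$ exceeds the bounds in those papers. Second, they depend on the number of bits in the weights. We do not obtain an exact, strongly polynomial algorithm for arbitrary real weights. Third, we have not implemented the algorithm and make no claim about its practical speed.

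## 6 Negative Weights

We now prove Theorem 1.2. We use the decomposition approach of Bernstein, Nanongkai and Wulff-Nilsen [4] (see also [6]), in the bottom-up form of Fischer et al. [12]. What we add is that every computation can be kept shallow. The vertex-by-vertex guarantee of Corollary 5.4 is needed here, because the auxiliary graphs can contain deep vertices.

An *ordered partition* is a sequence of disjoint sets covering $V$. An edge is *backward* if it goes from a later part to an earlier one. A part has *weak diameter* at most $D$ if every ordered pair of its vertices is at distance at most $D$ in the whole graph. The next lemma is a version of the decompositions in [2, 4], with span bounded in terms of $D$. Appendix A gives a proof.

**Lemma 6.1 (Decomposition).** *Given integer lengths $\ell\ge1$ and an even $D$ with $2\le D=O(n)$, we can sample an ordered partition with the following properties.*

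- *Each edge $e$ is backward with probability at most $\alpha\,\ell(e)/D$, where $1\le\alpha=O(\log^2n)$.*
- *Whp, all parts have weak diameter at most $D$, and the cost is $\tilde O(N)$ work and $\tilde O(D)$ span.*

**Lemma 6.2 (Removing negative edges).** *Let $c\ge-2$ be integer lengths of magnitude $\mathrm{poly}(nL)$, and let $\kappa$ be an integer with $4\le\kappa=O(n)$. Suppose that $c(Q)\ge|Q|-\kappa$ for every path, and $c(Q)\ge|Q|$ for every closed path. Then a potential that makes all lengths nonnegative can be found whp in $\tilde O(N)$ work and $\tilde O(\kappa)$ span.*

*Proof.* Let $\ell=c+3$. For a partition $\mathcal S$, let $\mu_{\mathcal S}(v)$ be the minimum of $c(Q)$ over the paths $Q$ that end at $v$ and stay in the part containing $v$. Fix a minimizer $Q_v$. The empty path is allowed, so $c(Q_v)\le0$. Consequently

$$-\kappa\le\mu_{\mathcal S}(v)\le0,\qquad |Q_v|\le\kappa,\qquad \ell(Q_v)\le3|Q_v|.$$

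Reweighting by $\mu_{\mathcal S}$ makes all edges inside parts nonnegative. Our goal is therefore to compute $\mu_{\{V\}}$.

If the parts have weak diameter at most $D$ under $\ell$, then $|Q_v|\le D$. Indeed, close $Q_v$ with a return path $Q'$ satisfying $\ell(Q')\le D$. Then $|Q_v|\le c(Q_v)+c(Q')\le D$.

Let $I=\lceil\log_2\kappa\rceil$. Level 0 consists of the partition into singletons, in any order, for which $\mu=0$. Each level $0<i<I$ consists of $\Theta(\log n)$ independent partitions from Lemma 6.1 with $D=2^i$. Level $I$ consists of $\{V\}$. Whp, every partition at level $i$ has $\ell(Q_v)\le3\cdot2^i$ for all $v$.

Fix such a partition $\mathcal S$ at level $i\ge1$, and a vertex $v$. In each partition at level $i-1$, the expected number of backward edges on $Q_v$ is at most $6\alpha$. Let $t=\lceil12\alpha\rceil$. By Markov's inequality and independence, whp some partition at level $i-1$ has at most $t$ backward edges on $Q_v$. For $i=1$ this holds simply because $|Q_v|\le2$. By a union bound, it holds for all $\mathcal S$ and $v$ together.

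We compute the functions $\mu$ level by level. For each $\mathcal S$ at level $i$ and $\mathcal S'$ at level $i-1$, build a graph on a root and the vertices $(v,a)$, for $v\in V$ and $0\le a\le t$. The root has an edge of length zero to each $(v,0)$. Every edge $(u,v)$ inside a part of $\mathcal S$ has copies of length $c(u,v)$, as follows:

- if it is backward in $\mathcal S'$, from $(u,a)$ to $(v,a+1)$ for all $a<t$;
- otherwise, from $(u,a)$ to $(v,a)$ for all $a$.

Let $j(v)\in\{1,\dots,n\}$ be the position of the part of $v$ in $\mathcal S'$. Give the root potential zero, and give $(v,a)$ the potential

$$\mu_{\mathcal S'}(v)-(\kappa+2)\big(j(v)+na\big).$$

This makes all lengths nonnegative. Root edges are nonnegative because all other potentials are negative. Edges inside a part of $\mathcal S'$ are handled by $\mu_{\mathcal S'}$. Along every other edge, $j(v)+na$ increases by at least one, so the new length is at least $-2-\kappa+(\kappa+2)=0$.

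Apply Corollary 5.4 from the root with $b=2$ and $H=\kappa+1$, and undo the reweighting. A path from the root projects to a path inside a part of $\mathcal S$. Hence every estimate for a copy of $v$ is at least $\mu_{\mathcal S}(v)$.

If $Q_v$ has at most $t$ backward edges in $\mathcal S'$, it lifts to a path from the root with at most $\kappa+1$ edges and length $\mu_{\mathcal S}(v)$. This lift is a shortest path, so its endpoint is shallow and receives its exact value. The minimum over all copies of $v$ and all $\mathcal S'$ is therefore $\mu_{\mathcal S}(v)$.

There are $O(\log^3n)$ pairs $(\mathcal S,\mathcal S')$. Each gives a graph of size $O(N\log^2n)$ with lengths of magnitude $\mathrm{poly}(nL)$, and the cost follows. ∎

*Proof of Theorem 1.2.* First suppose that we know $H$ with $h\le H\le n$. For a power of two $\eta$, possibly less than one, let $w_\eta(e)=\lfloor w(e)/\eta\rfloor+2$. Let $d_\eta$ denote distances from $s$ under $w_\eta$. Since $w(e)+\eta\le\eta\,w_\eta(e)\le w(e)+2\eta$, we have

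$$d(v)\le\eta\,d_\eta(v)\le d(v)+2H\eta. \tag{6}$$

A path $Q$ from $s$ to $v$ has $\eta\,w_\eta(Q)\ge d(v)+\eta|Q|$. So every shortest path from $s$ under $w_\eta$ has at most $2H$ edges.

Start with the smallest power of two $\eta>L$. Then $w_\eta\in\{1,2\}$, and a search of radius $2H$ computes $d_\eta$. To obtain $d_\eta$ from $d_{2\eta}$, set

$$c(u,v)=w_\eta(u,v)+2d_{2\eta}(u)-2d_{2\eta}(v).$$

We have $c\ge w_\eta-2w_{2\eta}\ge-2$. By (6), a path $Q$ from $u$ to $v$ satisfies

$$\eta\,c(Q)\ge w(Q)+\eta|Q|+d(u)-d(v)-4H\eta\ge\eta\,(|Q|-4H).$$

For a closed path the potentials cancel and $w(Q)\ge0$, so $c(Q)\ge|Q|$.

Lemma 6.2 with $\kappa=4H$ now makes all lengths nonnegative, and Corollary 5.4 with hop bound $2H$ yields $d_\eta$. After $O(\log(HL))$ halvings we have $2H\eta<1$, and then $d=\lfloor\eta\,d_\eta\rfloor$ by (6).

If $h$ is unknown, try $H=1,2,4,\dots$, capping $H$ at $n$ and repeating that value if necessary. Abort a run if a value leaves the ranges established above, or if a length that should be nonnegative is not. Accept its output $\delta$ only if all of the following hold:

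- $\delta(s)=0$;
- $\delta(v)\le\delta(u)+w(u,v)$ on every edge;
- $H$ steps of BFS from $s$, along the edges where equality holds, reach every vertex.

An accepted output is correct, and the first guess $H\ge h$ is accepted whp. The BFS supplies the tree. ∎

## 7 Related Work on Parallel SSSP

**Stepping algorithms.** Meyer and Sanders [21] introduced $\Delta$-stepping and analyzed it for random weights. Radius-Stepping [5] has worst-case guarantees on undirected graphs, in terms of how many hops a vertex needs to reach its nearest neighbors. The framework and the question studied here come from [11].

**Theoretical work on parallel SSSP.** Klein and Subramanian [20] combined rounding with scaling to compute exact distances in parallel. The closest technical predecessors of our algorithm are the reductions from exact to approximate distances in [8, 22]. Haeupler, Jiang and Saranurak [15] reduce the construction of shortcuts and hopsets to the case of shallow graphs. For real weights, strongly polynomial work-span tradeoffs appear in [17, 19].

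**Other settings.** Negative integer weights can be handled in near-linear sequential time [4, 6], and negative real weights in almost-linear time [16]. The parallel algorithms for negative integer weights in [2, 12] have span $n^{1/2+o(1)}$. Ashvinkumar [1] gives a near-linear-time approximation for restricted shortest paths, in which a second path cost is constrained. In our problem, $h$ is a property of the unconstrained optimum. In the CONGEST model, Ghaffari and Trygub [14] achieve polylogarithmic congestion in $\tilde O(n)$ rounds. Corollary 5.6 replaces $n$ by any known upper bound on $h$.

## A Sampling an Ordered Partition

We prove Lemma 6.1 using the light and heavy vertices of [4], the random ordering of [7], and the analysis of minimum ranks in [9].

**The construction.** Let $R=D/2$. The procedure is recursive and starts with $U=V$. A singleton is a final part. For a larger set $U$, all distances below are taken in $G[U]$.

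Sample $\Theta(\log n)$ vertices of $U$ uniformly with replacement. Search from each to radius $R$, both forward and backward. By Hoeffding's inequality, this estimates whp the sizes of all radius-$R$ out-balls and in-balls to within $0.05|U|$.

Call a vertex *out-light* if the estimate for its out-ball is at most $0.6|U|$, and define *in-light* in the same way. If neither $u$ nor $v$ is light in either direction, then the out-ball of $u$ meets the in-ball of $v$. The distance from $u$ to $v$ is then at most $D$.

Choose $\tau$ uniformly from $\{0,\dots,R-1\}$, and order the out-light vertices uniformly at random. Let $a(v)$ be the smallest rank of an out-light vertex that reaches $v$ within distance $\tau$, or $\infty$ if there is none. Define $a'(v)$ symmetrically, using the in-light vertices that $v$ reaches. Set

$$X_i=\{v:a(v)=i\},\qquad Y_i=\{v:a(v)=\infty,\ a'(v)=i\},$$

and let $Z$ contain the remaining vertices. Order the nonempty sets as

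$$Y_1,Y_2,\dots,\ Z,\ \dots,X_2,X_1.$$

The set $Z$ contains no light vertex, so it has weak diameter at most $D$ and becomes a final part. We recurse on the other sets, each of which has size at most $0.65|U|$. We stop after $O(\log n)$ levels, by which time the recursion has finished whp.

**Backward edges.** An edge $e=(u,v)$ of $G[U]$ becomes backward in this call only if $a(u)<a(v)$ or $a'(v)<a'(u)$.

For the first event, list the out-light vertices by increasing distance to $u$. Suppose the $j$-th one, $x$, determines $a(u)$ but does not reach $v$ within distance $\tau$. Then

$$\mathrm{dist}(x,u)\le\tau<\mathrm{dist}(x,u)+\ell(e),$$

and $x$ has the smallest rank among the first $j$ vertices of the list. These two conditions are independent, and they have probabilities at most $\ell(e)/R$ and $1/j$. Summing over $j$ gives $O(\ell(e)\log n/D)$. The second event is symmetric. Summing over the recursion levels gives $\alpha=O(\log^2n)$.

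**Cost.** The sets at one recursion level are disjoint, so they can share each bounded search. To compute $a$, use the buckets of Section 4 with requests that carry ranks. At step $t$, each vertex holds the smallest rank that reaches it within distance $t$. Whenever this value decreases, the vertex sends it along its outgoing edges.

The number of decreases at a vertex is at most the number of prefix minima of a random permutation, which is $O(\log n)$ whp. The same applies to $a'$. Each level therefore takes $\tilde O(N+D)=\tilde O(N)$ work and $\tilde O(D)$ span. ∎
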